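# One-dimensional marginals control convex functions: a comparison theorem for all log-concave measures

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a centered log-concave random vector. Let $Y$ be any random vector whose one-dimensional marginals have Laplace transforms no larger than those of $X$. We prove that $\mathbb EF(Y)\le \mathbb EF(CX)$ for every convex function $F$, where $C$ is universal. This extends Talagrand's subgaussian comparison theorem from the Gaussian measure to every log-concave measure, with no assumption of independence or symmetry. Consequently, the marginal moments of a log-concave vector determine the moments of each of its norms up to a universal factor, and the optimized variational and PAC-Bayesian bounds are always sharp. We also prove the generalized dual Sudakov conjecture of Mendelson, Milman and Paouris. The main tool is a dimension-free stability theorem for the Brunn–Minkowski inequality.

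## 1. Introduction

How well can a norm $N$ of a random vector be bounded from its one-dimensional marginals? Bahmani [Ba] obtains such bounds by integrating a pointwise inequality
$$N(x)^p\le \int|\langle u,x\rangle|^p\,d\lambda(u). \tag{1}$$
The PAC-Bayesian method uses mixtures of exponentials in the same way (see [Zhi]). A bound of either kind for $X$ also holds for every $Y$ with smaller marginals. It can therefore be sharp only if $X$ is, up to a constant, the largest vector with such marginals. We prove that every log-concave vector has this property.

### Previous results

**Gaussian $X$.** The comparison follows from Talagrand's majorizing measure theorem [T1]. Van Handel [vH], building on Liu [Li], strengthened it to all convex functions. Song and Talagrand [ST] gave a short proof.

**Independent coordinates.** Analogues of the majorizing measure theorem are due to Talagrand [T2], Latała [L1], Latała and Tkocz [LT], and, for log-concave tails, Hu, Wang and Wu [HWW]. For random signs the comparison was a question of Oleszkiewicz. Latała [L2] reduced it to the Bernoulli conjecture, which Bednorz and Latała proved [BL]. See [LZ, BMM1] for new proofs.

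**General log-concave $X$.** As a step toward extending Talagrand's theory, Latała [L3] and Mendelson, Milman and Paouris [MMP] conjectured a generalized Sudakov minoration. Both a primal and a dual form are stated in [MMP]. The dual form is proved there for ellipsoids and, up to logarithms, for cubes. The primal form for unconditional vectors is treated in [BMM2]. Recently Zhang [Zha] proved Latała's conjecture on weak and strong moments. This reduces $\|N(X)\|_p$ to marginal moments and $\mathbb EN(X)$, but it does not estimate $\mathbb EN(X)$. To our knowledge, no dimension-free comparison theorem was known for general log-concave $X$.

### New results

Write $\Lambda_X(\theta)=\log\mathbb Ee^{\langle\theta,X\rangle}\in(-\infty,\infty]$ and $\|\xi\|_p=(\mathbb E|\xi|^p)^{1/p}$. The letter $C$ denotes a universal constant that may change from line to line.

**Theorem 1.** *There is a universal constant $C_0$ with the following property. Let $X$ be a centered log-concave random vector in $\mathbb R^n$, and let $Y$ be any random vector in $\mathbb R^n$ with $\Lambda_Y\le\Lambda_X$. Then*
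$$\mathbb EF(Y)\le\mathbb EF(C_0X)\qquad\text{for every convex }F:\mathbb R^n\to\mathbb R .$$

The conclusion implies $\Lambda_Y\le\Lambda_{C_0X}$. So the theorem characterizes convex domination by a log-concave vector, up to a constant. The proof gives $C_0=3\cdot10^9$, which we have not optimized.

**Corollary 2.** *Let $X$ be log-concave, not necessarily centered. Suppose that $\mathbb E\langle u,Y\rangle^{2k}\le\mathbb E\langle u,X\rangle^{2k}$ for all $u\in\mathbb R^n$ and all integers $k\ge1$. Then for every norm $N$, every $p\ge1$ and every $s>0$,*
$$\|N(Y)\|_p\le C\|N(X)\|_p,\qquad \mathbb P(N(Y)>Cs)\le 10\,\mathbb P(N(X)>s).$$

Log-concavity cannot simply be dropped. Take $Y$ standard Gaussian and $X=\sqrt n\,g\,e_I$, where $g$ is standard normal and $I$ is an independent uniform index. The moment hypothesis holds, but for the $\ell_1$ norm $\mathbb EN(Y)=\sqrt n\,\mathbb EN(X)$.

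The next result says that the method (1) loses only a constant once different exponents may be mixed.

**Corollary 3.** *Let $X$ be log-concave with a density, let $N$ be a norm, and let $p\ge1$.*

*(a) Let $V_p$ be the infimum of $a_0+\sum_i a_i\,\mathbb E\langle u_i,X\rangle^{2k_i}$ over all finite families with $a_i\ge0$ and integers $k_i\ge1$ such that*
$$N(x)^p\le a_0+\sum_i a_i\langle u_i,x\rangle^{2k_i}\quad\text{for all }x.$$
*Then $\|N(X)\|_p\le V_p^{1/p}\le C\|N(X)\|_p$.*

*(b) There is a probability measure $\lambda$ on $\mathbb R^n$ such that*
$$\Big(\frac{N(x)}{C\|N(X)\|_p}\Big)^p\le\int e^{\langle\theta,x\rangle-\Lambda_X(\theta)}\,d\lambda(\theta)\quad\text{for all }x.$$

The PAC-Bayesian argument with prior $\lambda$ and confidence $1-e^{-p}$ works on the event that the integral in (b) is at most $e^p$. On that event, (b) gives $N(X)\le C\|N(X)\|_p$.

Let $Z_p(X)$ be the convex body with support function $u\mapsto\|\langle u,X\rangle\|_p$.

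**Theorem 4 (the generalized dual Sudakov conjecture of [MMP]).** *Let $X$ be symmetric and log-concave with a density. Let $N$ be a norm with unit ball $K$, and let $p\ge1$. Then at most $e^{Cp}$ translates of $C\,\mathbb EN(X)\,K$ with centers in $Z_p(X)$ can be pairwise disjoint.*

We do not prove the primal Sudakov conjecture. Our proofs use neither the majorizing measure theorem nor the Bernoulli theorem. Section 5 shows that the Bernoulli theorem follows from Theorem 1 applied to the cube.

### Standard facts

A probability measure $\mu$ is log-concave if $\mu((1-s)A+sB)\ge\mu(A)^{1-s}\mu(B)^s$ for compact $A,B$ and $0<s<1$. Equivalently, it has a log-concave density on the affine hull of its support. The class is closed under affine images, products and conditioning on convex sets, and the Laplace transform is finite near $0$. We use three further facts; see [BGVV, LV].

* **Grünbaum's inequality.** Every closed half-space containing the barycenter has measure at least $1/e$.
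* **Borell's lemma.** If $N$ is a seminorm, $s>0$ and $\alpha=\mathbb P(N(X)>s)<1$, then $\mathbb P(N(X)>rs)\le(\frac{\alpha}{1-\alpha})^{(r+1)/2}$ for $r\ge1$.
* **Moment growth.** $\|\langle u,X\rangle\|_{2p}\le C\|\langle u,X\rangle\|_p$ for $p\ge1$.

In Sections 2 and 3, $\mu$ is a log-concave probability measure with a density on $\mathbb R^n$. The barycenter of a set $A$ means the barycenter of $\mu(\,\cdot\mid A)$.

## 2. Dimension-free stability for the Brunn–Minkowski inequality

Any two convex sets contain subsets of polynomially comparable measure that have the same shape up to a universal factor.

**Theorem 5.** *Let $\kappa=2\cdot10^5$. Let $A,B\subset\operatorname{supp}\mu$ be compact convex sets of positive measure. There are compact convex sets $A_0\subset A$ and $B_0\subset B$, with barycenters $a$ and $b$, such that*
$$\mu(A_0)\mu(B_0)\ge(\mu(A)\mu(B))^4,\qquad \kappa^{-1}(A_0-a)\subset B_0-b\subset\kappa(A_0-a).$$

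We choose subsets that minimize a sumset ratio, as Petridis [Pe] does in additive combinatorics. We then cut them by parallel hyperplanes, as in the Hadwiger–Ohmann proof of the Brunn–Minkowski inequality. A telescoping comparison of increments, related to Step 3 below, appears in entropic form in [Zha]. There the comparison deteriorates with the relative entropy. Here the minimization makes it independent of the measures of the sets.

*Proof.* **Step 1: the extremal pair.** For compact convex sets $A'\subset A$ and $B'\subset B$ of positive measure, put
$$J(A',B')=\frac{\mu\big(\tfrac12(A'+B')\big)}{(\mu(A')\mu(B'))^{2/3}}.$$
Log-concavity gives $J(A',B')\ge(\mu(A')\mu(B'))^{-1/6}$. Also $J(A,B)\le(\mu(A)\mu(B))^{-2/3}$. Hence every pair with $J(A',B')\le J(A,B)$ satisfies
$$\mu(A')\mu(B')\ge(\mu(A)\mu(B))^4 .$$
Since $\mu$ has a density, it is continuous under Hausdorff convergence of compact convex sets. By Blaschke's selection theorem, $J$ therefore has a minimizer $(A_0,B_0)$, and this pair satisfies the required measure bound.

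Write $M=\frac12(A_0+B_0)$. If compact convex sets $A'\subset A_0$ and $B'\subset B_0$ have relative measures $\alpha,\beta>0$, then minimality gives
$$\mu\big(\tfrac12(A'+B')\big)\ge(\alpha\beta)^{2/3}\mu(M). \tag{2}$$

**Step 2: an inequality between quantiles.** Fix $v\ne0$. For $\alpha\in(0,1)$, define $f(\alpha)$ by
$$\mu\big(A_0\cap\{\langle v,x\rangle\ge f(\alpha)\}\big)=\alpha\,\mu(A_0).$$
Define $g$ in the same way for $B_0$. The density is positive on the interiors of $A_0$ and $B_0$. So $f$ and $g$ are well defined and decreasing, and their limits $f(0)$ and $g(0)$ are the maxima of $\langle v,\cdot\rangle$ on $A_0$ and $B_0$.

We claim that for $\alpha,\beta,\alpha',\beta'\in(0,1)$,
$$(\alpha\beta)^{2/3}+\big((1-\alpha')(1-\beta')\big)^{2/3}>1\quad\Longrightarrow\quad g(\beta)-g(\beta')\le f(\alpha')-f(\alpha). \tag{3}$$
Apply (2) first to the parts of $A_0,B_0$ above the levels $f(\alpha),g(\beta)$. Then apply it to the parts below the levels $f(\alpha'),g(\beta')$. If $f(\alpha)+g(\beta)>f(\alpha')+g(\beta')$, the two midpoint sets are disjoint subsets of $M$. Their measures would then add up to more than $\mu(M)$, which is impossible. This proves (3).

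Put $r=f(0)-\langle v,a\rangle$. Markov's inequality for the nonnegative function $f(0)-\langle v,x\rangle$ on $A_0$ gives
$$f(0)-f(\alpha)\le \frac r{1-\alpha}. \tag{4}$$

**Step 3: the tail.** Let $\varepsilon_k=\exp(-(6/5)^k)$. Since $(6/5)^{11}>7.4$, for $k\ge11$ we have
$$(\varepsilon_{k-11}\varepsilon_{k+1})^{2/3}\ge\varepsilon_k^{0.9}>2\varepsilon_k\ge1-(1-\varepsilon_k)^{4/3}.$$
So (3) gives
$$g(\varepsilon_{k+1})-g(\varepsilon_k)\le f(\varepsilon_k)-f(\varepsilon_{k-11}).$$
Sum over $k\ge11$. Each increment $f(\varepsilon_{j+1})-f(\varepsilon_j)$ occurs at most eleven times on the right. By (4),
$$g(0)-g(\varepsilon_{11})\le11\big(f(0)-f(1/e)\big)\le18r. \tag{5}$$

**Step 4: the bulk.** The concave function $\beta^{2/3}-\beta$ exceeds $0.006$ at both ends of $[\varepsilon_{11},2/3]$, and hence on the whole interval. Let $\eta=1/400$. For $\beta$ in this interval,
$$((1-\eta)\beta)^{2/3}+((1-\eta)(1-\beta-\eta))^{2/3}\ge(1-\eta)(1.006-\eta)>1 .$$
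Thus (3) and (4) give
$$g(\beta)-g(\beta+\eta)\le f(\eta)-f(1-\eta)\le400r.$$
Starting from $\varepsilon_{11}$, we pass $2/3$ in fewer than $400$ steps of length $\eta$. Therefore
$$g(\varepsilon_{11})-g(2/3)\le400^2r. \tag{6}$$

Since $1-1/e<2/3$, Grünbaum's inequality gives $g(2/3)\le\langle v,b\rangle$. Together with (5) and (6), this yields
$$\max_{x\in B_0}\langle v,x-b\rangle\le\kappa r=\kappa\max_{x\in A_0}\langle v,x-a\rangle .$$
The pair $(A_0,B_0)$ does not depend on $v$, so $B_0-b\subset\kappa(A_0-a)$. The other inclusion follows by exchanging the roles of the two sets. ∎

## 3. Translating convex sets

The half-space depth of a point $y$ is
$$d(y)=\inf_{u\in\mathbb R^n}\mu\{x:\langle u,x-y\rangle\ge0\}.$$
The following proposition is our substitute for the Gaussian shift inequality.

**Proposition 6.** *Let $K$ be a closed convex set with $\mu(K)>0$ and barycenter $b$. For all $y,v\in\mathbb R^n$,*
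$$\mu\big\{x\in y+\kappa(K-b):\ \langle v,x-y\rangle\ge0\big\}\ \ge\ \frac13\Big(\frac{\mu(K)\,d(y)}6\Big)^4 .$$

*Proof.* Call the right side $\rho$. We may assume $\rho>0$. For $a,z\in\mathbb R^n$ let
$$S(a,z)=\{x\in z+\kappa(K-a):\langle v,x-z\rangle\ge0\},$$
and let $\mathcal U=\{(a,z):\mu(S(a,z))\ge\rho\}$. The set $\{(a,z,x):x\in S(a,z)\}$ is closed and convex. Hence $\mathcal U$ is convex by log-concavity, and closed by Fatou's lemma. We must show that $(b,y)\in\mathcal U$.

Suppose not. By separation there are $u_1,u_2\in\mathbb R^n$ such that
$$\langle u_1,a-b\rangle+\langle u_2,z-y\rangle<0\quad\text{for all }(a,z)\in\mathcal U. \tag{7}$$
Let $D$ be the intersection of $\operatorname{supp}\mu$ with a large closed ball, and put
$$A=D\cap K\cap\{\langle u_1,x-b\rangle\ge0\},\qquad B=D\cap\{\langle u_2,x-y\rangle\ge0\}.$$
If the ball is large enough, then $\mu(B)\ge d(y)/2$, and $\mu(A)\ge\mu(K)/3$ by Grünbaum's inequality.

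Take $A_0,B_0$ from Theorem 5, and call their barycenters $a$ and $z$. Then $B_0\subset z+\kappa(K-a)$ and $\mu(B_0)\ge3\rho$. Grünbaum's inequality for $B_0$ gives $\mu(S(a,z))\ge\mu(B_0)/e\ge\rho$, so $(a,z)\in\mathcal U$. But $a\in A$ and $z\in B$, which contradicts (7). ∎

Let $X$ have law $\mu$, and let $\Lambda^*(y)=\sup_\theta\,(\langle\theta,y\rangle-\Lambda_X(\theta))$. Bounds of the following type are known [BC]; we include the short proof.

**Lemma 7.** $d(y)\ge\frac14e^{-2\Lambda^*(y)}$.

*Proof.* Fix $u\neq0$ and let $\xi=\langle u,X-y\rangle$. For every real $\lambda$ we have $e^{-\Lambda^*(y)}\le\mathbb Ee^{\lambda\xi}$. If $\xi<0$ almost surely, letting $\lambda\to\infty$ gives $\Lambda^*(y)=\infty$, and there is nothing to prove.

Otherwise the convex function $\psi(s)=-\log\mathbb P(\xi\ge s)$ is finite near $0$. Let $\lambda$ be a subgradient at $0$. Since $\xi$ has a continuous law, $\psi(\xi)$ is a standard exponential variable. Thus
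$$e^{-\Lambda^*(y)}\le\mathbb Ee^{\lambda\xi/2}\le\mathbb Ee^{(\psi(\xi)-\psi(0))/2}=2\,\mathbb P(\xi\ge0)^{1/2}.\qquad∎$$

*Proof of Theorem 4.* Let $\mu$ be the law of $X$. By symmetry, moment growth and the Paley–Zygmund inequality,
$$\mathbb P\big(\langle u,X\rangle\ge\tfrac12\|\langle u,X\rangle\|_p\big)\ge e^{-Cp}\quad\text{for every }u.$$
Hence $d(y/2)\ge e^{-Cp}$ for all $y\in Z_p(X)$.

The set $K'=2\,\mathbb EN(X)\,K$ has barycenter $0$ and measure at least $1/2$. Proposition 6 gives $\mu(y/2+\kappa K')\ge e^{-Cp}$ for $y\in Z_p(X)$. If the sets $y_i+2\kappa K'$ are disjoint, so are the sets $y_i/2+\kappa K'$. There are therefore at most $e^{Cp}$ of them. ∎

## 4. Proof of Theorem 1

If $X$ is supported in a linear subspace, then $\Lambda_Y\le0$ on its orthogonal complement, so $Y$ is supported in the same subspace. We may therefore assume that the law $\mu$ of $X$ has a density. The hypothesis also implies that $Y$ is integrable. Moreover $\mathbb EY=0$, because $\langle\theta,\mathbb EY\rangle\le\Lambda_X(\theta)=o(|\theta|)$ as $\theta\to0$.

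### 4.1. Reduction to a finite problem

By monotone convergence it suffices to treat $F(x)=\max_{i\in\Omega}(\langle t_i,x\rangle+\gamma_i)$ with $\Omega$ finite. Let $I$ be the first index attaining the maximum at $Y$, and let $P$ be its law. Discard the indices of probability zero. Subtracting a linear function from $F$, we may assume $\mathbb Et_I=0$.

Put $y_i=\mathbb E[Y\mid I=i]$. By Jensen's inequality, the data $(\Omega,P,t,y)$ satisfy
$$\sum_iP(i)\,t_i=0,\qquad\sum_iP(i)\,e^{\langle\theta,y_i\rangle}\le e^{\Lambda_X(\theta)}\quad\text{for all }\theta. \tag{8}$$

For nonempty $A\subset\Omega$, let $t_A$ and $y_A$ be the $P$-averages of $t_i$ and $y_i$ over $A$. For a partition $\mathcal A$ of $\Omega$, define
$$H(\mathcal A)=\sum_{A\in\mathcal A}P(A)\log\frac1{P(A)},\qquad \Phi(\mathcal A)=\sum_{A\in\mathcal A}P(A)\langle t_A,y_A\rangle,$$
$$W(\mathcal A)=\max\Big\{\sum_{A\in\mathcal A}P(A)\int\langle t_A,x\rangle\,d\mu_A(x):\ \sum_{A\in\mathcal A}P(A)\mu_A=\mu\Big\},$$
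where the $\mu_A$ are probability measures. Thus $W$ is an optimal transport value. In the Gaussian setting this functional goes back to Fernique; see [Li, vH].

Let $\mathcal A_*$ be the partition into singletons. We shall prove that (8) implies
$$\Phi(\mathcal A_*)\le C_0W(\mathcal A_*). \tag{9}$$
This suffices. Take a coupling $(I',X)$ with $I'\sim P$ that attains $W(\mathcal A_*)$. Then
$$\mathbb EF(Y)=\Phi(\mathcal A_*)+\mathbb E\gamma_I\le\mathbb E\big[\langle t_{I'},C_0X\rangle+\gamma_{I'}\big]\le\mathbb EF(C_0X).$$

We record one consequence of (8). Jensen's inequality gives $P(B)e^{\langle\theta,y_B\rangle}\le e^{\Lambda_X(\theta)}$ for every nonempty $B\subset\Omega$. Hence $\Lambda^*(y_B)\le\log(1/P(B))$. The function $\Lambda^*$ is convex, and it vanishes at $0$ because $X$ is centered. Lemma 7 now gives
$$d(\delta y_B)\ge\tfrac14P(B)^{2\delta}\qquad(0<\delta\le1). \tag{10}$$

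### 4.2. Compressing a refinement

The next lemma replaces a refinement by one of much smaller entropy. The resulting loss in $\Phi$ is bounded by the increase in $W$.

**Lemma 8.** *Assume (8). Let $\mathcal B$ refine $\mathcal A$, and let $0<\delta\le1$. Then $W(\mathcal B)\ge W(\mathcal A)$, and there is a partition $\mathcal G$ refining $\mathcal A$ such that*
$$H(\mathcal G)\le35+9H(\mathcal A)+16\delta H(\mathcal B), \tag{11}$$
$$\Phi(\mathcal B)-\Phi(\mathcal G)\le\frac{2\kappa}\delta\big(W(\mathcal B)-W(\mathcal A)\big). \tag{12}$$

*Proof.* Throughout the proof, $B$ denotes a cell of $\mathcal B$ and $A$ the cell of $\mathcal A$ containing it. Put $\pi_B=P(B)/P(A)$ and $s_B=t_B-t_A$. Then $\sum_{B\subset A}\pi_Bs_B=0$.

**Step 1: a convex set for each cell.** Let $(\mu_A)$ attain $W(\mathcal A)$, and set
$$w_A=\max\Big\{\sum_{B\subset A}\pi_B\int\langle s_B,x\rangle\,d\nu_B(x):\ \sum_{B\subset A}\pi_B\nu_B=\mu_A\Big\},$$
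where the $\nu_B$ are probability measures. Taking $\nu_B=\mu_A$ shows that $w_A\ge0$. The optimal measures $\nu_B$, taken over all $A$, are admissible for $W(\mathcal B)$. Therefore
$$0\le\sum_AP(A)w_A\le W(\mathcal B)-W(\mathcal A). \tag{13}$$

By Kantorovich duality [Vi, Theorem 5.10], there are numbers $c_B$ with $\sum_{B\subset A}\pi_Bc_B=0$ such that
$$w_A=\int\varphi_A\,d\mu_A,\qquad\text{where }\ \varphi_A(x)=\max_{B\subset A}\big(\langle s_B,x\rangle-c_B\big).$$
A maximum is at least an average, so $\varphi_A\ge0$. Let $K_A=\{\varphi_A\le2w_A\}$, a closed convex set. Markov's inequality gives $\mu_A(K_A)\ge1/2$, and this also holds when $w_A=0$. Hence $\mu(K_A)\ge P(A)/2$.

Let $b_A$ be the barycenter of $\mu(\,\cdot\mid K_A)$, and put $r_B=2w_A+c_B-\langle s_B,b_A\rangle$. Then
$$\langle s_B,x\rangle\le r_B\ \text{ for all }x\in K_A-b_A,\qquad\sum_{B\subset A}\pi_Br_B=2w_A. \tag{14}$$

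**Step 2: the partition and its entropy.** Define
$$S_B=\big\{x\in\delta y_B+\kappa(K_A-b_A):\ \langle s_B,x-\delta y_B\rangle\ge0\big\}.$$
Proposition 6 and (10) give $\mu(S_B)\ge\frac13\big(P(A)P(B)^{2\delta}/48\big)^4$. Thus
$$\sum_BP(B)\log\frac1{\mu(S_B)}\le17+4H(\mathcal A)+8\delta H(\mathcal B).$$

Let $z_1,z_2,\dots$ be independent samples from $\mu$. Let $k_B$ be the first $k$ with $z_k\in S_B$. Then $\mathbb E\log k_B\le\log\mathbb Ek_B=\log(1/\mu(S_B))$. So we can fix a realization for which
$$\sum_BP(B)\log k_B\le17+4H(\mathcal A)+8\delta H(\mathcal B).$$

Form $\mathcal G$ by merging the cells $B$ that have the same parent $A$ and the same index $k_B$. Give the cell labelled $(A,k)$ the weight $P(A)/(2k^2)$. These weights sum to at most one, so Gibbs' inequality gives
$$H(\mathcal G)\le H(\mathcal A)+\log2+2\sum_BP(B)\log k_B .$$
This proves (11).

**Step 3: the loss.** Suppose that $B$ and $B'$ lie in the same cell $G\in\mathcal G$. Then $S_B\cap S_{B'}$ contains a point $z$, and
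$$\delta\langle s_B,y_B-y_{B'}\rangle\le\langle s_B,z-\delta y_{B'}\rangle\le\kappa r_B .$$
The first inequality uses $z\in S_B$. The second uses $z\in S_{B'}$ and (14). Averaging over $B'\subset G$ gives $\langle s_B,y_B-y_G\rangle\le\kappa r_B/\delta$.

Since $\sum_{B\subset G}P(B)(y_B-y_G)=0$, we may replace $t_B$ by $s_B$ in the next sum. Using (14) again,
$$\Phi(\mathcal B)-\Phi(\mathcal G)=\sum_G\sum_{B\subset G}P(B)\langle t_B,y_B-y_G\rangle\le\frac\kappa\delta\sum_BP(B)r_B=\frac{2\kappa}\delta\sum_AP(A)w_A .$$
Now (13) gives (12). ∎

### 4.3. A greedy sequence of partitions

Let $\mathcal A_0=\{\Omega\}$. Given $\mathcal A_j$, let $\mathcal A_{j+1}$ maximize $\Phi$ among all partitions that refine $\mathcal A_j$ and have entropy at most $100^{j+1}$. This family is finite and contains $\mathcal A_j$.

For $j\ge0$, apply Lemma 8 with $\mathcal A=\mathcal A_j$, $\mathcal B=\mathcal A_{j+2}$ and $\delta=1/3000$. The resulting partition $\mathcal G$ refines $\mathcal A_j$, and
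$$H(\mathcal G)\le(35+9+54)\,100^j\le100^{j+1}.$$
So $\mathcal G$ was a competitor in the choice of $\mathcal A_{j+1}$, and $\Phi(\mathcal G)\le\Phi(\mathcal A_{j+1})$. By (12),
$$\Phi(\mathcal A_{j+2})-\Phi(\mathcal A_{j+1})\le6000\kappa\,\big(W(\mathcal A_{j+2})-W(\mathcal A_j)\big).$$

Both sides telescope. By Lemma 8, $0=W(\mathcal A_0)\le W(\mathcal A_j)\le W(\mathcal A_*)$ for every $j$. For large $j$ the partition $\mathcal A_*$ is itself a competitor, so $\Phi(\mathcal A_j)\ge\Phi(\mathcal A_*)$. Summing over $j$, we obtain
$$\Phi(\mathcal A_*)\le12000\kappa\,W(\mathcal A_*)+\max_{H(\mathcal A)\le100}\Phi(\mathcal A). \tag{15}$$
This holds in every dimension and for all data satisfying (8).

### 4.4. Removing the last term

We finish by tensorization, a device also used in [Li, vH]. Apply (15) to the log-concave measure $\mu^{\otimes m}$ on $\mathbb R^{nm}$, the space $(\Omega^m,P^{\otimes m})$, and the vectors
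$$t_{\mathbf i}=(t_{i_1},\dots,t_{i_m}),\qquad y_{\mathbf i}=(y_{i_1},\dots,y_{i_m}).$$
These data satisfy (8). The left side of (15) becomes $m\Phi(\mathcal A_*)$. The transport value is at most $mW(\mathcal A_*)$, because a coupling of the products induces a coupling in each coordinate.

Let $R$ bound all the Euclidean norms $|t_i|$ and $|y_i|$. Since $t_I$ is centered, Hoeffding's lemma gives $\mathbb Ee^{\langle\theta,t_{\mathbf I}\rangle}\le e^{R^2|\theta|^2/2}$ for $\mathbf I\sim P^{\otimes m}$ and $\theta\in\mathbb R^{nm}$. By Jensen's inequality as in Section 4.1, every nonempty $A\subset\Omega^m$ satisfies
$$|t_A|^2\le2R^2\log\frac1{P^{\otimes m}(A)}.$$
Also $|y_A|\le R\sqrt m$. By the Cauchy–Schwarz inequality, the last term of (15) is at most $R^2\sqrt{200m}$. Thus
$$m\,\Phi(\mathcal A_*)\le12000\kappa\,m\,W(\mathcal A_*)+R^2\sqrt{200m}.$$
Divide by $m$ and let $m\to\infty$. Since $12000\kappa\le3\cdot10^9$, this proves (9) and Theorem 1. ∎

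## 5. Consequences

### Proof of Corollary 2

Let $X'$ be a copy of $X$ and let $U$ be uniform on $[-1,1]$, with $X,X',U$ independent. The vector $X^\circ=X-X'+U\,\mathbb EX$ is symmetric and log-concave. By Jensen's inequality, for $q\ge1$,
$$\|\langle u,X\rangle\|_q\le\|\langle u,X-\mathbb EX\rangle\|_q+|\langle u,\mathbb EX\rangle|\le3\|\langle u,X^\circ\rangle\|_q .$$
Let $\varepsilon$ be a random sign independent of $Y$. Expanding the hyperbolic cosine gives $\Lambda_{\varepsilon Y}\le\Lambda_{3X^\circ}$. Put $C_1=9C_0$. For every even convex $F$, Theorem 1 and convexity give
$$\mathbb EF(Y/C_1)\le\mathbb EF(X^\circ/3)\le\tfrac13\big(2\,\mathbb EF(X)+F(\mathbb EX)\big)\le\mathbb EF(X). \tag{16}$$
Taking $F=N^p$ proves the moment bound.

For the tail bound we may assume $\alpha=\mathbb P(N(X)>s)\le1/10$. Borell's lemma gives
$$\mathbb E(N(X)-s)_+\le s\int_1^\infty\Big(\frac\alpha{1-\alpha}\Big)^{(r+1)/2}dr\le2s\alpha .$$
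Apply (16) to $F=(N-s)_+$. Markov's inequality then gives $\mathbb P(N(Y)>2C_1s)\le2\alpha$. ∎

### Proof of Corollary 3

**(a)** The lower bound follows by taking expectations. For the upper bound, put $m=\mathbb EN(X)^p$ and $F=(N/C_1)^p$. Let $\mathcal Q$ be the convex set of polynomials
$$Q(x)=a_0+\sum_ia_i\langle u_i,x\rangle^{2k_i}$$
with all $a_i\ge0$ and $\mathbb EQ(X)\le m$. Choose $Q_1=a\sum_jx_j^{2k}\in\mathcal Q$ with $a>0$ and $2k>p$. Then $Q_1\ge F$ outside some closed ball $D$.

Let $\sigma$ be a probability measure on $D$, and put $L=m^{-1}\sup_{Q\in\mathcal Q}\int Q\,d\sigma$. The constant polynomial $m$ shows that $L\ge1$. If $L<\infty$, a vector $Y$ with law $L^{-1}\sigma+(1-L^{-1})\delta_0$ satisfies the hypothesis of Corollary 2. By (16), $\int F\,d\sigma\le Lm$. So, whether or not $L$ is finite,
$$\sup_{Q\in\mathcal Q}\int(Q-F)\,d\sigma\ge0 .$$
The probability measures on $D$ form a weakly compact convex set. The minimax theorem therefore provides $Q_2\in\mathcal Q$ with $Q_2\ge F-m$ on $D$. Hence $F\le m+Q_1+Q_2$ everywhere, and $V_p\le3C_1^pm$.

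**(b)** By (a), the function $(N(x)/(C\|N(X)\|_p))^p$ is bounded by a convex combination of the constant $1$ and functions of the form $\langle u,x\rangle^{2k}/\mathbb E\langle u,X\rangle^{2k}$.

Fix one such pair $(u,k)$. Put $s=10\|\langle u,X\rangle\|_{2k}$ and $\theta=ku/s$. Markov's inequality and Borell's lemma give $\mathbb P(|\langle u,X\rangle|>rs)\le e^{-2k(r+1)}$ for $r\ge1$. Integrating, we get $e^{\Lambda_X(\pm\theta)}\le e^k+1\le e^{2k}$. Since $\cosh z\ge(z/(2k))^{2k}$,
$$\frac12\sum_\pm e^{\pm\langle\theta,x\rangle-\Lambda_X(\pm\theta)}\ge\frac{\langle u,x/(20e)\rangle^{2k}}{\mathbb E\langle u,X\rangle^{2k}} .$$
The constant $1$ corresponds to $\theta=0$. Apply the bound from (a) at $x/(20e)$, and take for $\lambda$ the corresponding mixture of the points $0$ and $\pm\theta$. ∎

### The Bernoulli theorem as a special case

To indicate the strength of Theorem 1, we deduce the theorem of Bednorz and Latała [BL] for a finite set $T\subset\mathbb R^n$. Let $G$ be standard Gaussian and let $\varepsilon$ be uniform on $\{\pm1\}^n$. The statement is
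$$\inf_{(a_t)_{t\in T}}\Big[\max_t\|a_t\|_{\ell_1}+\mathbb E\max_t\langle t-a_t,G\rangle\Big]\le C\,\mathbb E\max_t\langle t,\varepsilon\rangle .$$

Consider the families $v_t=\mathbb E[G\mathbf 1_{\{\tau=t\}}]$, where $\tau$ is a $T$-valued variable coupled with $G$. They form a compact convex set, and $\mathbb E\max_t\langle t-a_t,G\rangle$ is the maximum of $\sum_t\langle t-a_t,v_t\rangle$ over this set. By the minimax theorem, the infimum above equals $\sum_t\langle t,v_t\rangle$ for one such family satisfying $\sum_t\|v_t\|_{\ell_\infty}\le1$.

Choose a probability vector $\sigma$ with $\sigma_t\ge\|v_t\|_{\ell_\infty}$. Let $\zeta\in\{0,1\}$ be an independent fair coin. Put $\tau'=\tau$ if $\zeta=1$, and let $\tau'$ be an independent sample from $\sigma$ if $\zeta=0$.

The vector $Y=\mathbb E[\zeta G\mid\tau']$ equals $v_t/(\mathbb P(\tau=t)+\sigma_t)$ on $\{\tau'=t\}$. So $\|Y\|_{\ell_\infty}\le1$. Jensen's inequality also gives $\Lambda_Y(\theta)\le|\theta|^2/2$. Splitting $\theta$ into its large and small coordinates, we get
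$$\Lambda_Y(\theta)\le\sum_i\min(|\theta_i|,\theta_i^2)\le\Lambda_{CX}(\theta),$$
where $X$ is uniform on $[-1,1]^n$. Theorem 1 and Jensen's inequality now give
$$\sum_t\langle t,v_t\rangle=2\,\mathbb E\langle\tau',Y\rangle\le C\,\mathbb E\max_t\langle t,X\rangle\le C\,\mathbb E\max_t\langle t,\varepsilon\rangle .$$
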